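\documentclass[final]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bt}{\bar\tau}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

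\begin{document}

\title[Loss of energy under Signorini conditions]{The wave equation with Signorini conditions: Frequency cascades and loss of energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L85, 35L05, 35L20, 74M15, 74M20}
\keywords{Signorini condition, hyperbolic variational inequality, conservation of energy, whispering gallery modes}

\begin{abstract}
We study the balance of energy for the wave equation with a unilateral constraint on the boundary. Lebeau and Schatzman proved that energy is conserved in a half space, and Kim constructed weak solutions in every smooth bounded domain. We show that conservation of energy fails in the disk. There are smooth initial data and an arbitrarily small force, continuous in time with values in $L^2$, for which every weak solution that obeys the energy inequality loses all of its energy at a prescribed instant. In particular, for these data no weak solution satisfies the energy identity at all times. The same happens in a smooth convex domain of any higher dimension. The proof uses a sequence of weak impacts to move the energy of a whispering gallery mode to infinite frequency in finite time.
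\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A rigid obstacle at rest pushes a body only where the two are in contact, and there the body does not move in the direction of the push. One therefore expects a frictionless obstacle to do no work. This expectation guides the design of numerical methods for dynamic contact; see \cite{DEP,CHR} and the references therein. For solutions of finite energy, however, the contact pressure and the boundary velocity are too rough to be multiplied, and the argument is only formal.

Here we show that its conclusion is false for the basic model of the subject. Let $\Omega\subset\R^d$ be a smooth bounded domain, with boundary $\Gamma$ and outer normal $\nu$. The wave equation with \emph{Signorini conditions} reads
\begin{equation}\label{eq:Signorini}
\begin{dcases}
 u_{tt}-\Delta u=f, &\text{in }(0,T)\times\Omega,\\
 u\ge0,\quad \partial_\nu u\ge0,\quad u\,\partial_\nu u=0, &\text{on }(0,T)\times\Gamma,\\
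 u(0)=u_0,\quad u_t(0)=u_1, &\text{in }\Omega.
\end{dcases}
\end{equation}
We call the trace of $u$ the \emph{gap}, and $\partial_\nu u$ the \emph{pressure}. The identity in question is
\begin{equation}\label{eq:identity}
 E[u](t)=E[u](0)+\int_0^t\!\int_\Omega fu_t,\qquad
 E[u](t)=\frac12\int_\Omega\left(|u_t(t)|^2+|\nabla u(t)|^2\right).
\end{equation}
When $\Omega$ is replaced by a half space, Lebeau and Schatzman \cite{LS} proved existence, uniqueness and conservation of energy, under some regularity assumptions on the data. Kim \cite{Kim} then obtained weak solutions in smooth bounded domains by compensated compactness. His method does not give \eqref{eq:identity}. To our knowledge, for $d\ge2$ it has remained open whether weak solutions satisfy \eqref{eq:identity}, and also whether at least one of them does.

We answer both questions in the negative; see Theorem~\ref{thm:main}. In the unit disk, and for any $T_*\in(0,T)$, we construct smooth initial data of unit energy, an arbitrarily small force $f\in C([0,T];L^2(\Omega))$, and a weak solution whose energy stays close to one on $[0,T_*)$ and which vanishes on $[T_*,T]$. Every weak solution with these data that obeys the energy inequality agrees with ours on $[0,T_*]$. Hence no weak solution satisfies \eqref{eq:identity} for all $t\in[0,T]$.

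The mechanism is the following. A convex boundary traps waves, the so-called whispering gallery modes. Consider such a mode with unit energy and angular frequency $\lambda$. Up to small powers of $\lambda$, its amplitude on $\Gamma$ is $\lambda^{-2/3}$, and a total impulse of size $\lambda^{-1/3}$ is enough to drain it. We apply this impulse through many short pulses of pressure, placed where the gap is smallest. They are timed so that the energy goes to a mode of angular frequency $2\lambda$. The Signorini conditions are then enforced exactly by waves that meet $\Gamma$ transversally, and these carry very little energy. The doubling can be repeated infinitely often before $T_*$.

Let us place this among related results. The problem on an interval is well posed, and its approximation is analyzed in \cite{SB,DPPR}. For a viscoelastic rod, Petrov and Schatzman \cite{PS} constructed a solution whose losses are purely viscous. If the obstacle acts in the interior, as for the string in \cite{Sch}, energy may be lost simply because an impact law has not been specified. No choice of this kind is available in our example, since the motion is unique up to $T_*$. Gallery modes are known to degrade linear dispersive estimates; see \cite{Iva} and, for Robin conditions, \cite{San}.

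Several ideas that we use come from elsewhere. Transferring energy through a designed sequence of nearly complete exchanges between a few modes is the strategy of \cite{CKSTT,Tao}. Compensating a frequency mismatch by modulating the coupling periodically is the quasi-phase matching of nonlinear optics \cite{ABDP}. The use of a force to absorb the errors in a construction of anomalous dissipation appears in \cite{BD}. Our uniqueness proof is a relative energy argument in the sense of \cite{Daf}, and we avoid resonances with Jarn\'ik's method for counting lattice points on convex curves \cite{Jar}.

The paper proceeds as follows. Section~\ref{sec:prelim} fixes the notion of solution, proves a uniqueness criterion, and collects the linear estimates that we need in the disk. In Section~\ref{sec:selection} we choose the modes that carry the energy. Section~\ref{sec:doubling} constructs a solution that doubles the frequency once. In Section~\ref{sec:loss} we join these solutions, prove the main result, and discuss its extensions and limits.

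\section{Notation and preliminaries}\label{sec:prelim}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Omega)$, and set
\[
 \Box=\partial_t^2-\Delta,\qquad \|v(t)\|_\cE^2=\|v(t)\|_{H^1(\Omega)}^2+\|v_t(t)\|^2 .
\]
The relation $x\lesssim y$ means $x\le Cy$ with $C$ independent of all frequencies and indices, and $x\approx y$ means $x\lesssim y\lesssim x$. In an estimate that holds for every exponent or order of differentiation $a$, the constant may depend on $a$.

\subsection{Weak solutions}
Let $X=L^\infty(0,T;H^1(\Omega))\cap W^{1,\infty}(0,T;L^2(\Omega))$, and let $X_+$ be the cone of its elements with nonnegative trace on $\Gamma$. Elements of $X$ are continuous in $L^2(\Omega)$ and weakly continuous in $H^1(\Omega)$. Their traces are thus continuous in $L^2(\Gamma)$. Let $f\in L^1(0,T;L^2(\Omega))$. If $u,v\in X$ and $u_t$ is weakly continuous in $L^2(\Omega)$, we put
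\[
 \cL_u(v;s,t)=(u_t,v)\Big|_s^t+\int_s^t\left[(\nabla u,\nabla v)-(u_t,v_t)-(f,v)\right].
\]
This is a continuous function of $s$ and $t$. We use the customary variational formulation; cf.~\cite{Kim}.

\begin{Definition}[weak solution]\label{def:weak}
A function $u\in X_+$ is a weak solution of \eqref{eq:Signorini} if $u_t$ is weakly continuous in $L^2(\Omega)$, the initial conditions hold, and
\[
 \cL_u(v-u;0,T)\ge0,\qquad\forall v\in X_+.
\]
Its energy balance is $\cB[u](t)=E[u](t)-\int_0^t(f,u_t)$. We say that $u$ is \emph{admissible} if $\cB[u](t)\le\cB[u](0)$ for all $t\in[0,T]$, \emph{dissipative} if $\cB[u]$ is nonincreasing on $[0,T]$, and \emph{conservative} if $\cB[u]$ is constant on $[0,T]$.
\end{Definition}

Since $\cB[u]$ is lower semicontinuous, it suffices to check admissibility for almost every $t$. Take as test functions $u+\phi v$ and $u\pm\phi u$, where $\phi=\phi(t)$ approximates the indicator function of $[s,t]$. This gives
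\begin{equation}\label{eq:localized}
 \cL_u(v;s,t)\ge0\quad\forall v\in X_+,\qquad \cL_u(u;s,t)=0 .
\end{equation}
In particular, $\cL_u(v;s,t)$ depends only on the trace of $v$. If this trace is smooth, then
\[
 \cL_u(v;s,t)=\int_{[s,t]\times\Gamma}v\diff N
\]
for a finite measure $N\ge0$, the pressure. By continuity, $N$ does not charge the sets $\{t\}\times\Gamma$.

\subsection{A uniqueness criterion}
In the solutions that we construct, the contact set grows only through impacts that occur simultaneously on whole patches of $\Gamma$. The next definition captures this.

\begin{Definition}[tame solution]\label{def:tame}
Let $I$ be a compact interval. A function $\bar u\in C(I;H^1(\Omega))\cap C^1(I;L^2(\Omega))$ is a tame solution with force $f$ if:
\begin{enumerate}[(i)]
\item It satisfies $\Box\bar u=f$ and $\partial_\nu\bar u=\bar N$ in the variational sense, and $I$ is a finite union of intervals on each of which $\bar N$ is the restriction of a smooth function on $I\times\Gamma$.
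\item Its trace $\bar\gamma$ is smooth on $I\times\Gamma$, and $\bar\gamma\ge0$, $\bar N\ge0$, $\bar\gamma\bar N=0$.
\item For every $s\in I$ other than the right endpoint there are $s'>s$ and $\kappa>0$ such that
\[
 \partial_t\bar N\le\kappa\bar N,\qquad-\partial_t\bar\gamma\le\kappa\bar\gamma\qquad\text{on }(s,s')\times\Gamma .
\]
\end{enumerate}
\end{Definition}

\begin{Lemma}[weak-strong uniqueness]\label{lem:unique}
A tame solution $\bar u$ on $[0,T]$ is a conservative weak solution. It is the only admissible weak solution with its force and initial data.
\end{Lemma}
\begin{proof}
We have $\cL_{\bar u}(v;s,t)=\int_s^t\int_\Gamma\bar Nv$, so $\bar u$ is a weak solution. Let $u$ be any weak solution with the same force, with trace $\gamma$ and pressure $N$. If $\bar N$ is smooth on $(s,t)\times\Gamma$, then
\begin{multline}\label{eq:cross}
 \left[(u_t,\bar u_t)+(\nabla u,\nabla\bar u)\right]_s^t
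 =\int_s^t(f,u_t+\bar u_t)+\int_{[s,t]\times\Gamma}\partial_t\bar\gamma\diff N\\
 +\left[\int_\Gamma\bar N\gamma\right]_{s+}^{t-}-\int_s^t\!\int_\Gamma\gamma\,\partial_t\bar N .
\end{multline}
To see this, mollify both equations in time, test each one with the time derivative of the other mollified solution, and integrate by parts the term that contains $\bar N$. On compact subintervals of $(s,t)$ we may pass to the limit. Indeed, $(u,u_t)$ is weakly continuous, $(\bar u,\bar u_t)$ is strongly continuous, and $N$ does not charge time slices. The same facts allow us to reach the endpoints.

The smooth function $\bar\gamma\ge0$ vanishes where $\bar N>0$. Hence $\bar N\partial_t\bar\gamma=\bar\gamma\,\partial_t\bar N=0$, and \eqref{eq:cross} with $u=\bar u$ shows that $\bar u$ is conservative.

Now let $u$ be admissible, with the same data as $\bar u$. Let $s$ be the largest time such that $(u,u_t)=(\bar u,\bar u_t)$ on $[0,s]$, and suppose that $s<T$. Set $w=u-\bar u$ and $\cR=E[w]$. Add the energy inequality of $u$ to the energy identity of $\bar u$, and subtract \eqref{eq:cross}. Since $\bar N(s+)\gamma(s)=0$ and $\bar N\gamma\ge0$, for $t>s$ close to $s$ we obtain
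\[
 \cR(t)\le-\int_{[s,t]\times\Gamma}\partial_t\bar\gamma\diff N+\int_s^t\!\int_\Gamma\gamma\,\partial_t\bar N
 \le\kappa\left[\cL_u(\bar u;s,t)+\cL_{\bar u}(u;s,t)\right].
\]
By \eqref{eq:localized}, the last bracket equals
\[
 \cL_{\bar u}(w;s,t)-\cL_u(w;s,t)=\int_s^t\left(\|w_t\|^2-\|\nabla w\|^2\right)-(w_t(t),w(t)).
\]
As $\|w(t)\|^2\le2T\int_s^t\cR$, Young's inequality gives $\cR(t)\le C(\kappa,T)\int_s^t\cR$. Thus $\cR$ vanishes to the right of $s$, which contradicts the choice of $s$.
\end{proof}

\subsection{The Neumann modes of the disk}
Until Corollary~\ref{cor:higher}, $\Omega$ is the unit disk, with polar coordinates $(r,\theta)$. For $n,k\ge1$ let $\omega_{n,k}$ be the $k$-th positive zero of $J_n'$, where $J_n$ is the Bessel function. Set
\[
 \varphi_{n,k}=\frac{J_n(\omega_{n,k}r)}{J_n(\omega_{n,k})}e^{\ii n\theta},\qquad
 g_{n,k}=\frac{2\omega_{n,k}}{\omega_{n,k}^2-n^2}\approx\frac1{\omega_{n,k}-n}.
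\]
The $\varphi_{n,k}$ are Neumann eigenfunctions, with eigenvalue $\omega_{n,k}^2$ and trace $e^{\ii n\theta}$. They form an orthogonal basis of the functions with angular frequency $n$, and Lommel's integral gives
\begin{equation}\label{eq:modenorm}
 \|\varphi_{n,k}\|^2=\pi\left(1-\frac{n^2}{\omega_{n,k}^2}\right)=\frac{2\pi}{g_{n,k}\,\omega_{n,k}} .
\end{equation}
The energy will be carried by the rotating waves
\[
 \cM(n,k)=\left\{\re\left(c\,e^{-\ii\omega_{n,k}t}\varphi_{n,k}\right):\ c\in\mathbb C,\ |c|^2=g_{n,k}/n\right\}.
\]
Each of them has energy $\pi\omega_{n,k}/n$. The set $\cM(n,k)$ is invariant under time translations, and rotations act transitively on it.

We rely on two classical expansions. Let $-\alpha_k$ be the $k$-th zero of the derivative of the Airy function $\operatorname{Ai}$. By \cite[\S9.9(iv)]{DLMF},
\begin{equation}\label{eq:Airy}
 \alpha_k^{3/2}=z_k-\frac7{32z_k}+O(k^{-3}),\qquad z_k=\frac{3\pi}8(4k-3).
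\end{equation}
Olver's uniform expansion \cite{Olv}, \cite[\S10.21(viii)]{DLMF} implies that
\begin{equation}\label{eq:Olver}
 \omega_{n,k}=n+\alpha_k(n/2)^{1/3}+O(1),\qquad\text{uniformly for }1\le k\le n^{1/10}.
\end{equation}
Since $\alpha_1>1$, we have $\omega_{n,1}-n>n^{1/3}/2$ for all large $n$. Only such $n$ will occur.

The next estimate bounds the boundary response to a pressure of frequency $\mu$ that acts during a time $L$.

\begin{Lemma}[spectral sum]\label{lem:sum}
Let $n$ be large, $\mu\in\R$ and $L\in(0,1]$. Set $\xi=\max\{||\mu|-n|,n^{1/3}\}$. Then
\[
 \cS(n,\mu,L):=\sum_{k\ge1}g_{n,k}\min\left\{L,\frac1{|\omega_{n,k}-|\mu||}\right\}
 \lesssim\frac L\xi+\frac{\log(2+\xi)}{\sqrt{n\xi}} .
\]
The right hand side is a decreasing function of $\xi>0$.
\end{Lemma}
\begin{proof}
Let $x_k=\omega_{n,k}-n$ and $x_*=|\mu|-n$. The function $v(s)=\sqrt sJ_n(s)$ solves $v''+(1-(n^2-1/4)/s^2)v=0$. If $x\ge1$, the coefficient is at most $3x/n$ on $[n,n+x]$. The zeros of $J_n$ and $J_n'$ interlace. Hence, by Sturm's theorem, a subinterval of $(0,x]$ of length $y$ contains $O(1+y\sqrt{x/n})$ of the points $x_k$.

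Consider first the $x_k\notin[\xi/2,2\xi]$. They satisfy $|x_k-x_*|\gtrsim\max\{x_k,\xi\}$; notice that $x_k<\xi/2$ forces $\xi=|x_*|$. For dyadic $x\gtrsim n^{1/3}$ there are $O(x^{3/2}n^{-1/2})$ points with $x_k\approx x$. These terms thus contribute at most a multiple of
\[
 \sum_{x\text{ dyadic}}\frac{\sqrt{x/n}}{\max\{x,\xi\}}\lesssim\frac1{\sqrt{n\xi}} .
\]
We group the remaining $x_k$ by the least integer $i\ge0$ with $|x_k-x_*|\le2^i/L$. There are $O(\log(2+\xi))$ groups, and group $i$ contributes $O\big(\xi^{-1}2^{-i}L\,(1+2^iL^{-1}\sqrt{\xi/n})\big)$. Adding these bounds proves the estimate. The monotonicity follows by differentiation.
\end{proof}

\subsection{An auxiliary lifting}
Away from glancing frequencies, the gap and the pressure can be prescribed independently. We denote by $(\sigma,n)\in\R\times\Z$ the Fourier variables dual to $(t,\theta)$. We fix $I_0=[-1/5,1/5]$, and a smooth function $\chi_\Gamma(r)$ that vanishes for $r\le2/3$ and equals one for $r\ge3/4$.

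\begin{Lemma}[transversal waves]\label{lem:lift}
Let $h\in H^1(\R\times\Gamma)$ and $p\in L^2(\R\times\Gamma)$ be real, with Fourier transforms supported in $\{|\sigma|\ge2|n|\}$. There is $z\in C(I_0;H^1(\Omega))\cap C^1(I_0;L^2(\Omega))$ such that $\Box z=0$, $z=h$ and $\partial_\nu z=p$ on $I_0\times\Gamma$, and
\[
 \sup_{t\in I_0}\|z(t)\|_\cE\lesssim\|h\|_{H^1(\R\times\Gamma)}+\|p\|_{L^2(\R\times\Gamma)} .
\]
\end{Lemma}
\begin{proof}
In the variable $s=\log r$ the transformed wave equation is $y_{ss}+qy=0$, with $q=\sigma^2r^2-n^2$. Solve it with $y=\hat h$ and $y_s=\hat p$ at $r=1$. For $r\in[2/3,1]$ and $|\sigma|\ge2|n|$ we have $q\approx\sigma^2$ and $|q_s|\lesssim q$. By Gr\"onwall's lemma, $|y_s|^2+(1+q)|y|^2$ is bounded by a multiple of its value at $r=1$.

Let $z_1$ be the inverse transform of $\chi_\Gamma y$, and let $F=\Box z_1$. Then $z_1\in H^1(\R\times\Omega)$ and $F\in L^2(\R\times\Omega)$, with norms bounded as in the statement, and $F=0$ for $r>3/4$. If the data have compact spectrum, then $z_1$ is smooth and
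\[
 \frac{\mathrm d}{\mathrm dt}E[z_1]=(F,\partial_tz_1)+\int_\Gamma p\,\partial_th .
\]
Thus $\|z_1\|_\cE^2$ and its derivative are integrable on $\R$, which gives the uniform bound for $z_1$. By density, the bound and the continuity in time extend to general data.

Finally, let $z_2$ solve $\Box z_2=F$ in the plane, with zero data at $t=0$. For $t\in I_0$ it is supported in $\{r\le19/20\}$. The function $z=z_1-z_2$ has the required properties.
\end{proof}

\section{Selection of the modes}\label{sec:selection}

A pressure that is locked to the phases of two modes contains all integer combinations of their frequencies. We must ensure that these combinations do not excite a third mode. We cannot check this for a given pair of Airy zeros, but it is enough to know that good pairs exist.

\begin{Proposition}[nonresonant indices]\label{prop:select}
Let $M$ be sufficiently large, $K=M^{50}$ and $K'\in[K,2K]$. For every integer $k_1\in[K,2K]$ there is an integer $k_2\in[K',2K']$ such that
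\begin{equation}\label{eq:select}
 \left|m^{1/3}\alpha_k-(m-2l)\alpha_{k_1}-2^{1/3}l\alpha_{k_2}\right|\ge K^{-2}
\end{equation}
for all integers $1\le m\le M$, $|l|\le M$ and $k\ge1$, except for $(m,l,k)=(1,0,k_1)$ and $(m,l,k)=(2,1,k_2)$.
\end{Proposition}
\begin{proof}
Assume first that $l=0$ or $m=2l$. Here every $k_2\in[K',2K']$ will do. The left hand side of \eqref{eq:select} is $m^{1/3}|\alpha_k-p^{2/3}\alpha_{k_*}|$, where $(p,k_*)=(m,k_1)$ in the first case and $(p,k_*)=(l,k_2)$ in the second. If \eqref{eq:select} fails, then $k\approx pk_*$ and
\begin{equation}\label{eq:close}
 |\alpha_k^{3/2}-p\alpha_{k_*}^{3/2}|\lesssim(MK)^{1/3}K^{-2}=o(1/K).
\end{equation}
By \eqref{eq:Airy}, $z_k-pz_{k_*}=O(M/K)$. This number is an integer multiple of $3\pi/8$, so it is zero. Using \eqref{eq:Airy} once more,
\[
 \alpha_k^{3/2}-p\alpha_{k_*}^{3/2}=\frac7{32z_{k_*}}\left(p-\frac1p\right)+O(pK^{-3}).
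\]
This is compatible with \eqref{eq:close} only if $p=1$. Then $k=k_*$, and we are in one of the two exceptional cases.

Now fix $(m,l)$ with $l\ne0$ and $m\ne2l$. Call an integer $x\in[K',2K']$ \emph{bad} if \eqref{eq:select} fails for $k_2=x$ and some $k=k(x)$. We claim that there are $O(KM^{-4})$ bad integers. As there are $O(M^2)$ pairs $(m,l)$, this will finish the proof.

With $c_0=(3\pi/2)^{2/3}$ we have $\alpha_k=c_0(k-3/4)^{2/3}+O(k^{-4/3})$. Define
\[
 \Upsilon(x)=y_0+y_1(x-3/4)^{2/3},\qquad y_0=\frac{(m-2l)\alpha_{k_1}}{c_0m^{1/3}},\qquad y_1=\frac{2^{1/3}l}{m^{1/3}} .
\]
Both $|y_0|K^{-2/3}$ and $|y_1|$ lie between constant multiples of $M^{-1}$ and $M$. A bad $x$ satisfies $\alpha_{k(x)}/c_0=\Upsilon(x)+O(MK^{-4/3})$. Hence no $x$ with $\Upsilon(x)<-K^{2/3}M^{-5}$ is bad. Since $|\Upsilon'|\gtrsim K^{-1/3}M^{-1}$, only $O(KM^{-4})$ integers satisfy $|\Upsilon(x)|\le K^{2/3}M^{-5}$.

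There remains the interval on which $\Upsilon>K^{2/3}M^{-5}$. On it, a bad $x$ satisfies $(k(x)-3/4)^{2/3}=\Upsilon(x)+O(M^{10}K^{-4/3})$. Since $\Upsilon\lesssim MK^{2/3}$, this gives
\[
 k(x)=F(x)+O(M^{11}/K),\qquad F=3/4+\Upsilon^{3/2}.
\]
Moreover, $F''=-\frac13y_0y_1(x-3/4)^{-4/3}\Upsilon^{-1/2}$, so that $M^{-3}/K\lesssim|F''|\lesssim M^5/K$. Suppose that a subinterval of length at most $M^{12}$ contains more than $3M^8$ bad integers. Choose three of them, $x_1<x_2<x_3$, with consecutive distances at least $M^8$. For some $\bar x\in(x_1,x_3)$, the integer
\[
 (x_3-x_2)k(x_1)-(x_3-x_1)k(x_2)+(x_2-x_1)k(x_3)
\]
equals
\[
 (x_3-x_1)\left[\tfrac12F''(\bar x)(x_2-x_1)(x_3-x_2)+O(M^{11}/K)\right].
\]
The first term in the bracket has modulus $\gtrsim M^{13}/K$, so this integer is not zero. On the other hand, it is $O(M^{41}/K)=o(1)$. This contradiction proves the claim.
\end{proof}

\section{Frequency doubling}\label{sec:doubling}

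Given a large integer $\lambda$, we define
\begin{equation}\label{eq:parameters}
 \ve=\lambda^{-1/10^5},\quad\beta=\ve^4,\quad M=\ve^{-9},\quad K=K(\lambda)=M^{50}=\lambda^{0.0045},\quad T_\lambda=\lambda^{-1/6}.
\end{equation}
These exponents are not optimized. The building block of our construction is the following result.

\begin{Theorem}[frequency doubling]\label{thm:doubling}
Let $\lambda$ be a sufficiently large integer, $k_1\in[K(\lambda),2K(\lambda)]$ an integer, and $U_1\in\cM(\lambda,k_1)$. There are an integer $k_2\in[K(2\lambda),2K(2\lambda)]$, a wave $U_2\in\cM(2\lambda,k_2)$, and a tame solution $u$ on $I_0$ with force $f\in C(I_0;L^2(\Omega))$, such that:
\begin{enumerate}[(i)]
\item The trace of $u$ is positive for $t\notin[-T_\lambda,2T_\lambda]$.
\item On $I_0$ we have $\|u\|_\cE\lesssim1$ and $\|f\|+\|u\|+\|u_t\|_{H^1(\Omega)'}\lesssim\ve$.
\item $\|u-U_1\|_\cE\lesssim\ve$ for $t\le0$, and $\|u-U_2\|_\cE\lesssim\ve$ for $t\ge T_\lambda$.
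\end{enumerate}
\end{Theorem}

The proof takes up the whole section. We solve a model with two modes, turn its forcing into a pulsed pressure, estimate the exact response to this pressure, and close the gap where the pressure acts.

Let $k_2$ be given by Proposition~\ref{prop:select} with $K'=K(2\lambda)$. For $q=1,2$, let $\omega_q$, $g_q$ and $\varphi_q$ be the quantities with indices $(q\lambda,k_q)$. Set
\[
 b_q=\sqrt{\frac{g_q}{q\lambda}},\qquad g=g_1,\qquad A=b_1 .
\]
By \eqref{eq:Olver},
\begin{equation}\label{eq:sizes}
 g\approx g_2\approx\lambda^{-1/3}K^{-2/3},\qquad A\approx b_2,\qquad A^2/g=1/\lambda .
\end{equation}
After a rotation we may assume that $U_1=-b_1\re(e^{-\ii\omega_1t}\varphi_1)$.

\subsection{A model with two modes}
We first show that a nonnegative force, applied at the lowest point of a profile with two harmonics, can convert the first harmonic completely into the second.

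\begin{Lemma}[complete conversion]\label{lem:model}
There are numbers $\delta_1,\delta_2\approx1/T_\lambda$, a function $V:\R\to[0,\infty)$, and Lipschitz functions $c_1,c_2:\R\to\mathbb C$ with the following properties.
\begin{enumerate}[(i)]
\item $V=0$ outside $[0,T_\lambda]$. On $[0,T_\lambda]$ it is smooth, $V\approx V_0:=A/(gT_\lambda)$, and $|V'|\lesssim V_0/T_\lambda$.
\item $c_q'=\ii\delta_qc_q+\ii g_qV$, with $|c_q|\lesssim A$ and $|c_q'|\lesssim A/T_\lambda$.
\item $(c_1,c_2)(0)=(-b_1,0)$ and $(c_1,c_2)(T_\lambda)=(0,-b_2)$.
\item For $t\in[0,T_\lambda]$, the function $\cW(t,x)=\re\left(c_1(t)e^{\ii x}+c_2(t)e^{2\ii x}\right)$ attains its minimum over $x$ at $x=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\varpi=\pi/T_\lambda$, $g_*=g_1+2g_2$, and
\[
 \delta_1=\varpi\sqrt{\frac{g_*}{4g_2}},\qquad\delta_2=\varpi\sqrt{\frac{g_*}{2g_1}},\qquad s_0=\sqrt{\frac{g_1g_2}{\lambda g_*}} .
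\]
On $[0,T_\lambda]$ define
\[
 P=\frac{b_1}2(1+\cos\varpi t),\quad Q=\frac{b_2}2(1-\cos\varpi t),\quad S=s_0\sin\varpi t,\quad V=\frac{\delta_1P+2\delta_2Q}{g_*},
\]
and put $c_1=-P-\ii S$ and $c_2=-Q+\ii S/2$. The constants satisfy
\[
 2\delta_1s_0=\varpi b_1,\qquad\delta_2s_0=\varpi b_2,\qquad g_2\delta_1b_1=g_1\delta_2b_2=\tfrac12\varpi s_0g_* .
\]
It follows that
\[
 P'=-\delta_1S,\qquad Q'=\tfrac12\delta_2S,\qquad S'=\delta_1P-g_1V=2g_2V-2\delta_2Q .
\]
These are the equations in (ii). We use them, with $V=0$, to extend $c_q$ to $\R$. Properties (i)--(iii) now follow from \eqref{eq:sizes}.

For (iv) we compute
\[
 \cW(t,x)-\cW(t,0)=(1-\cos x)\left[P+4Q\cos^2(x/2)+S\sin x\right].
\]
Since $g_*\ge2\sqrt{2g_1g_2}$, we have $s_0^2\le b_1b_2/2$, that is, $S^2\le2PQ$. Therefore
\[
 |S\sin x|\le2\sqrt{2PQ}\,|\cos(x/2)|\le P+4Q\cos^2(x/2),
\]
and the bracket is nonnegative.
\end{proof}

We introduce the frequencies and phases
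\[
 \mu_q=\omega_q+\delta_q,\qquad\mu_{m,l}=(m-2l)\mu_1+l\mu_2,\qquad\zeta(t,\theta)=\lambda\theta-\mu_1t,\qquad\psi(t)=(2\mu_1-\mu_2)t,
\]
so that $m\zeta+l\psi=m\lambda\theta-\mu_{m,l}t$. The field that we wish to follow, and its trace, are
\begin{equation}\label{eq:ideal}
 w_0=\re\sum_{q=1}^2c_q(t)e^{-\ii\mu_qt}\varphi_q,\qquad W=\re\left(c_1e^{\ii\zeta}+c_2e^{\ii(2\zeta+\psi)}\right).
\end{equation}
By Lemma~\ref{lem:model}, $w_0=U_1$ for $t\le0$. For $t\ge T_\lambda$, $w_0$ coincides with a wave $U_2\in\cM(2\lambda,k_2)$.

Let $1\le m\le M$ and $|l|\le M$. Then $\mu_{m,l}=m\lambda+O(M/g)$, and
\begin{equation}\label{eq:nonres}
 |\omega_{m\lambda,k}-\mu_{m,l}|\gtrsim\lambda^{1/3}K^{-2}\qquad\text{unless }(m,l,k)\in\{(1,0,k_1),(2,1,k_2)\}.
\end{equation}
For $k\le\lambda^{1/10}$ this follows from \eqref{eq:Olver} and \eqref{eq:select}, because the errors are $O(M\lambda^{1/6})$. For larger $k$ we have $\omega_{m\lambda,k}-m\lambda\gtrsim\lambda^{2/5}$, which is much larger than $M/g$. The case $(m,l,k)=(2,0,k_2)$ of \eqref{eq:nonres} gives the lower bound in
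\begin{equation}\label{eq:beat}
 1/T_\lambda\le|\psi'|\lesssim1/g .
\end{equation}

\subsection{The contact pressure}
The pressure consists of pulses of duration $\tau$, centered at the times $t_i=i\bt$, $i\in\Z$. We take
\begin{equation}\label{eq:steps}
 \tau=\frac{\ve\beta}\lambda,\qquad\ve^{21}gT_\lambda\le\bt\le2\ve^{21}gT_\lambda,\qquad\frac{\lambda\bt}\pi\in\sqrt2+\Z .
\end{equation}
This is possible because $\ve^{21}\lambda gT_\lambda\ge\lambda^{2/5}$. The last condition will prevent the pulses from exciting gallery modes that rotate in the opposite direction.

Fix an even function $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int\rho=2\pi$, and let $\hat\rho(\xi)=\frac1{2\pi}\int\rho(x)e^{-\ii\xi x}\diff x$. For $s\in(0,1)$, the $2\pi$-periodization of $s^{-1}\rho(\cdot/s)$ is $\rho_s(x)=\sum_{m\in\Z}\hat\rho(sm)e^{\ii mx}$. We define
\begin{equation}\label{eq:pressure}
 N(t,\theta)=V(t)\,\frac\bt\tau\sum_{i\in\Z}\mathbf 1_{\{|t-t_i|<\tau/2\}}\,\rho_\beta(\zeta(t_i,\theta))\,\rho_{\beta^2}(\psi(t_i))\ge0 .
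\end{equation}
Call $i$ \emph{active} if $\dist(t_i,[0,T_\lambda])<\tau/2$ and $\dist(\psi(t_i),2\pi\Z)\le\beta^2$. Only active indices contribute to \eqref{eq:pressure}. By \eqref{eq:beat}, their number is at most a multiple of
\begin{equation}\label{eq:active}
 (1+T_\lambda|\psi'|)\left(1+\frac{\beta^2}{\bt|\psi'|}\right)\lesssim\frac{\beta^2T_\lambda}\bt\approx\frac1{\ve^{13}g}.
\end{equation}
The mean of $N(t,\cdot)$ is $O(V_0\bt/(\beta^2\tau))$, and $\|N\|_{L^\infty}\lesssim V_0\bt/(\beta^3\tau)\approx\ve^9A/\tau$. Hence $\|N\|_{L^1}\lesssim A/g$, and
\begin{equation}\label{eq:NL2}
 \|N\|_{L^2(\R\times\Gamma)}^2\lesssim\frac{\ve^9A^2}{g\tau}=\ve^4 .
\end{equation}

Write $N=\sum_{m\in\Z}N_m(t)e^{\ii m\lambda\theta}$. The same bounds show that the total variation of each $N_m$ is $O(A/(g\tau))$. For any $\mu$, the function $e^{\ii\mu t}\frac\bt\tau\sum_i\mathbf 1_{\{|t-t_i|<\tau/2\}}e^{-\ii\mu t_i}$ is $\bt$-periodic. Expanding it in a Fourier series we obtain, with convergence in $L^2(\R)$,
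\begin{equation}\label{eq:expansion}
 N_m(t)=V(t)\sum_{l,p\in\Z}\hat\rho(\beta m)\hat\rho(\beta^2l)\sinc\left(\frac{\tau\mu_{m,l,p}}2\right)e^{-\ii\mu_{m,l,p}t},\qquad\mu_{m,l,p}=\mu_{m,l}+\frac{2\pi p}\bt .
\end{equation}
Here $\sinc x=x^{-1}\sin x$.

\subsection{The response to the pressure}
Let $w$ solve $\Box w=0$ and $\partial_\nu w=N-N_0$, with $w=U_1$ for $t\le0$. By \eqref{eq:modenorm}, the coefficient $y$ of $\varphi_{m\lambda,k}$ in $w$ satisfies $y''+\omega_{m\lambda,k}^2y=g_{m\lambda,k}\,\omega_{m\lambda,k}N_m$. For $m,k\ge1$ we set
\[
 Z^\pm_{m,k}(t)=\int_0^te^{\pm\ii\omega_{m\lambda,k}s}N_m(s)\diff s,
\]
with two exceptions: from $Z^+_{q,k_q}$, $q=1,2$, we subtract $\int_0^te^{-\ii\delta_qs}V(s)\diff s$. Duhamel's formula and Lemma~\ref{lem:model}(ii) give $w=w_0+v$, where
\begin{equation}\label{eq:remainder}
 v=\re\sum_{m,k\ge1}\ii g_{m\lambda,k}\left(e^{-\ii\omega_{m\lambda,k}t}Z^+_{m,k}-e^{\ii\omega_{m\lambda,k}t}Z^-_{m,k}\right)\varphi_{m\lambda,k}.
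\end{equation}
The following estimate shows that the trace of $v$ is smaller than $A$ by a factor $\beta^2$. It also justifies the convergence of the series.

\begin{Lemma}[remainder]\label{lem:remainder}
Let $B_{m,k}=\sup_t(|Z^+_{m,k}|+|Z^-_{m,k}|)$. For every $a\ge0$,
\begin{equation}\label{eq:tracebound}
 \sum_{m,k\ge1}(1+\beta m)^ag_{m\lambda,k}B_{m,k}\lesssim\beta^2A .
\end{equation}
In addition,
\begin{equation}\label{eq:energybound}
 \sum_{m,k\ge1}g_{m\lambda,k}\,\omega_{m\lambda,k}B_{m,k}^2\lesssim\ve^3 .
\end{equation}
\end{Lemma}
\begin{proof}
The total variation of $V$ is $O(V_0)$. Thus, for $\omega>0$ and $\mu\in\R$,
\[
 \sup_t\left|\int_0^tV(s)e^{\ii(\pm\omega-\mu)s}\diff s\right|\lesssim V_0\min\left\{T_\lambda,\frac1{|\omega-|\mu||}\right\}.
\]
Write $n=m\lambda$ and $\xi_p=||\mu_{m,l,p}|-n|$. Since $n\tau=\ve\beta m$, we have
\[
 |\sinc(\tau\mu_{m,l,p}/2)|\lesssim\frac{1+\beta m}{1+\tau\xi_p}.
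\]
Apart from the two subtractions, the term $(l,p)$ of \eqref{eq:expansion} therefore contributes to \eqref{eq:tracebound} at most a multiple of
\begin{equation}\label{eq:oneterm}
 V_0\,\Lambda_{m,l}\,\frac{\cS(n,\mu_{m,l,p},T_\lambda)}{1+\tau\xi_p},\qquad\Lambda_{m,l}=(1+\beta m)^{a+1}|\hat\rho(\beta m)\hat\rho(\beta^2l)|.
\end{equation}
For fixed $(m,l)$, any interval of length $1/\bt$ contains $\xi_p$ for only $O(1)$ indices $p$. We distinguish three groups of terms.

First, let $\max\{m,|l|\}>M$. By Lemma~\ref{lem:sum}, the sum over $p$ of the fraction in \eqref{eq:oneterm} is $O(1/\tau)$. Since $\beta^2M=1/\ve$ and $\hat\rho$ decays rapidly, the sum of $\Lambda_{m,l}$ over this group is smaller than any power of $\lambda^{-1}$. This group is negligible.

Second, let $m,|l|\le M$ and $p=0$. Outside the two exceptional triples, \eqref{eq:nonres} allows us to replace $T_\lambda$ by $L=CK^2\lambda^{-1/3}$ in the definition of $\cS$. Lemma~\ref{lem:sum} then bounds the sum over $k$ by $CK^2\lambda^{-2/3}$. The total is at most a multiple of
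\[
 V_0M^2K^2\lambda^{-2/3}\lesssim AK^3\lambda^{-1/6}\lesssim\beta^2A .
\]
For an exceptional triple, the coefficient in \eqref{eq:expansion} is $1+O(\beta^2)$, because $\hat\rho$ is even and $\lambda\tau\le\beta$. After the subtraction, its contribution through $Z^+$ is $O(\beta^2gV_0T_\lambda)=O(\beta^2A)$. Its contribution through $Z^-$ is $O(gV_0/\lambda)$, which is smaller.

Third, let $m,|l|\le M$ and $p\ne0$. By \eqref{eq:steps}, for some integer $p'$,
\[
 \mu_{m,l,p}-n=\frac{2\pi p}\bt+O(M/g),\qquad\mu_{m,l,p}+n=\frac{2\pi(m\sqrt2+p')}\bt+O(M/g).
\]
We have $|m\sqrt2+p'|\ge1/(4m)$ and $M^2\bt/g=o(1)$. Hence $\xi_p\gtrsim1/(M\bt)$. We apply Lemma~\ref{lem:sum} separately to the $O(1)$ terms with $\xi_p<1/\bt$ and to the rest, and get
\[
 \sum_{p\ne0}\frac{\cS(n,\mu_{m,l,p},T_\lambda)}{1+\tau\xi_p}
 \lesssim\left(MT_\lambda\bt+\sqrt{\frac{M\bt}n}+\frac\bt{\sqrt{n\tau}}\right)\log\lambda
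 \lesssim\frac{\bt\log\lambda}{\sqrt{\ve\beta m}} .
\]
The last step uses $M^2T_\lambda\le1$ and $M\tau\le\bt$. Since $\sum_{m,l}\Lambda_{m,l}(\beta m)^{-1/2}\lesssim\beta^{-3}$, this group contributes at most a multiple of
\[
 V_0\bt\,\beta^{-3}\ve^{-1/2}\log\lambda\approx A\ve^{17/2}\log\lambda\lesssim\beta^2A .
\]
This proves \eqref{eq:tracebound}.

An integration by parts, together with the bound on the variation of $N_m$, gives $\omega_{m\lambda,k}B_{m,k}\lesssim A/(g\tau)$. The subtracted terms also obey this bound, since $\lambda V_0T_\lambda\le A/(g\tau)$. By \eqref{eq:tracebound}, the sum in \eqref{eq:energybound} is thus at most a multiple of $\beta^2A^2/(g\tau)=\ve^3$.
\end{proof}

We now remove the high temporal frequencies of $w$. Fix an even $\chi\in C_c^\infty(-3,3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]$. Let $\cP$ be the Fourier multiplier in $(t,\theta)$ with symbol $\chi(\sigma/n)$ for $n\ne0$, and zero for $n=0$. The symbol of $1-\cP$ is supported in $\{|\sigma|\ge2|n|\}$, as Lemma~\ref{lem:lift} requires. On the angular frequency $n\neq0$, the operator $\cP$ is a convolution in time. The $a$-th derivative of its kernel has $L^1$ norm $O(|n|^a)$. Clearly
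\begin{equation}\label{eq:filtered}
 \Box\cP w=0,\qquad\partial_\nu\cP w=\cP N .
\end{equation}

Since $\chi(\mu_q/(q\lambda))=1$, the operator $\cP$ changes the coefficient $c_qe^{-\ii\mu_qt}$ in \eqref{eq:ideal} by $O(A/(\lambda T_\lambda))$, and its derivative by $O(A/T_\lambda)$. When we differentiate \eqref{eq:remainder} in time, the terms that contain $N_m$ cancel. The two subtractions leave a term of norm $O(gV_0\|\varphi_q\|)=O(1/(\lambda T_\lambda))$. By \eqref{eq:modenorm} and \eqref{eq:energybound}, we conclude that
\begin{equation}\label{eq:wclose}
 \sup_t\|\cP w-w_0\|_\cE\lesssim\ve^{3/2}+\frac1{\lambda T_\lambda}\lesssim\ve .
\end{equation}
Let $\partial^a$ stand for any derivative of order $a$ in $(t,\theta)$. By the same observations and \eqref{eq:tracebound}, on $\R\times\Gamma$ we have
\begin{equation}\label{eq:traces}
 |\cP w-W|\lesssim\beta^2A,\qquad|\partial^a\cP W|\lesssim A\lambda^a,\qquad|\partial^a\cP v|\lesssim\beta^2A(\lambda/\beta)^a .
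\end{equation}

\subsection{Closing the gap}
We first raise the trace of $\cP w$ by a function of time, just enough to make it positive. Let $e_0(t)=-\min_\theta W(t,\theta)$. This minimum depends on $t$ only through $c_1$, $c_2$ and $\psi$. By \eqref{eq:beat}, $e_0$ is thus Lipschitz with constant $O(A/g)$. Let $e_1$ be a mollification of $e_0$ at scale $1/\lambda$, so that $|e_1-e_0|\lesssim A/(g\lambda)\lesssim\beta^2A$. Define
\[
 e(t)=\chi(t)\left(e_1(t)+C_0\beta^2A\right),\qquad G=e+\cP w|_\Gamma .
\]
We fix the constant $C_0$ so large that, by \eqref{eq:traces},
\begin{equation}\label{eq:G}
 \beta^2A\le G-(W+e_0)\lesssim\beta^2A\qquad\text{for }|t|\le2 .
\end{equation}
In particular, $G$ is smooth and positive for $|t|\le2$. We also have
\begin{equation}\label{eq:e}
 \|e\|_{H^1(\R\times\Gamma)}\lesssim A/g=(g\lambda)^{-1/2}\lesssim\ve .
\end{equation}

For an active index $i$, let
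\[
 R_i=\left\{(t,\theta):\ |t-t_i|\le\beta/\lambda,\ \dist(\zeta(t_i,\theta),2\pi\Z)\le3\beta\right\}.
\]
This set is a union of rectangles with sides $\approx\beta/\lambda$. For different $i$, the corresponding time intervals are disjoint.

\begin{Lemma}[small gap]\label{lem:gap}
For every active $i$ and every integer $a\ge0$, we have $|\partial^aG|\lesssim\beta^2A(\lambda/\beta)^a$ on $R_i$.
\end{Lemma}
\begin{proof}
For $a\ge2$ we have $A\lambda^a\le\beta^2A(\lambda/\beta)^a$. The bound then follows from \eqref{eq:traces} and $|\partial^ae|\lesssim A\lambda^a$.

For $a=0$, let $|t-t_i|\le\beta/\lambda$, and let $t^*$ be the point of $[0,T_\lambda]$ closest to $t$. Then $\dist(\psi(t),2\pi\Z)\lesssim\beta^2$ and $|c_q(t)-c_q(t^*)|\lesssim\beta^2A$. Hence $W(t,\theta)=\cW(t^*,\zeta(t,\theta))+O(\beta^2A)$, uniformly in $\theta$. By Lemma~\ref{lem:model}(iv),
\[
 W(t,\theta)+e_0(t)=\cW(t^*,\zeta(t,\theta))-\cW(t^*,0)+O(\beta^2A).
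\]
On $R_i$ we have $\dist(\zeta,2\pi\Z)\lesssim\beta$, and $0$ is a critical point of $\cW(t^*,\cdot)$. The right hand side is thus $O(\beta^2A)$, and \eqref{eq:G} gives the bound.

The case $a=1$ follows from the cases $a=0$ and $a=2$ by interpolation on each rectangle.
\end{proof}

Next we cancel $G$ on the support of $N$. The correction has to be a transversal wave, so we give it a time profile with many vanishing moments. Let $a_0=10^6$, and fix $\vartheta\in C_c^\infty(\R)$ such that
\begin{equation}\label{eq:profile}
\begin{gathered}
 \vartheta=1\text{ on }[-\tfrac12,\tfrac12],\qquad\vartheta<1\text{ elsewhere},\qquad\vartheta'\le0\text{ on }[\tfrac12,1],\\
 \int s^a\vartheta(s)\diff s=0,\qquad a=0,\dots,a_0-1 .
\end{gathered}
\end{equation}
To construct it, take a bump supported in $[-1,1]$ with the first three properties, and let $m_a$ be its moments. Choose $\vartheta_a\in C_c^\infty(1,2)$, $0\le a<a_0$, dual to the monomials of degree less than $a_0$. Then subtract $\sum_am_aL^{-a-1}\vartheta_a(s/L)$ from the bump, with $L$ large.

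Let $\chi_i(\theta)=\chi(\beta^{-1}\dist(\zeta(t_i,\theta),2\pi\Z))$, and define
\begin{equation}\label{eq:h}
 h=-G\sum_{i\text{ active}}\chi_i(\theta)\,\vartheta\left(\frac{t-t_i}\tau\right).
\end{equation}
Since $\tau=\ve\beta/\lambda$, for large $\lambda$ the $i$-th term is supported in $R_i$.

\begin{Lemma}[cost of the correction]\label{lem:cost}
We have $\|h\|_{H^1(\R\times\Gamma)}\lesssim\ve$ and $\|\cP h\|_{H^3(\R\times\Gamma)}\lesssim\ve$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:gap}, $|h|+|\partial h|\lesssim\beta^2A/\tau$. By \eqref{eq:active}, the support of $h$ has measure $O(\beta\tau/(\ve^{13}g))$. Therefore
\[
 \|h\|_{H^1}^2\lesssim\frac{\beta^5A^2}{\ve^{13}g\tau}=\ve^2 .
\]
By \eqref{eq:profile}, $\vartheta$ is the derivative of order $a_0$ of a compactly supported function. Let $n\ne0$ and $|\sigma|\le3|n|$. In the integral that defines $\hat h(\sigma,n)$, we integrate by parts $a_0$ times in $t$, taking the derivatives off this function, and $a_0+10$ times in $\theta$. Lemma~\ref{lem:gap} gives
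\[
 |\hat h(\sigma,n)|\lesssim\tau^{a_0}\left(\frac\lambda\beta+|n|\right)^{a_0}\left(1+\frac{\beta|n|}\lambda\right)^{-a_0-10}=\ve^{a_0}\left(1+\frac{\beta|n|}\lambda\right)^{-10}.
\]
Since $\ve^{a_0}=\lambda^{-10}$, it follows that $\|\cP h\|_{H^3}\lesssim\lambda^{-10}(\lambda/\beta)^4\lesssim\ve$.
\end{proof}

All the pieces are now in place.

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Let $z$ be given by Lemma~\ref{lem:lift}, with trace $e+(1-\cP)h$ and normal derivative $(1-\cP)N$. The function $e$ is allowed here because it does not depend on $\theta$. On $I_0$ we define
\[
 u=\cP w+z+\chi_\Gamma\cP h,\qquad f=\Box(\chi_\Gamma\cP h).
\]
By \eqref{eq:filtered}, $\Box u=f$ and $\partial_\nu u=N$. The trace of $u$ is
\[
 \gamma=G+h=G\left(1-\sum_{i\text{ active}}\chi_i(\theta)\,\vartheta\left(\frac{t-t_i}\tau\right)\right).
\]
This function is smooth. It is nonnegative because $G>0$, $0\le\chi_i\le1$ and $\vartheta\le1$. It vanishes on the support of $N$, and it is positive for $t\notin[-T_\lambda,2T_\lambda]$. This proves (i), and conditions (i) and (ii) of Definition~\ref{def:tame}.

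Let us check condition (iii) of that definition. Between consecutive jumps, either $N=0$ or $\partial_tN=(V'/V)N$. For the gap, fix a time $s$. If $\vartheta((s-t_i)/\tau)<1$ for all active $i$, then $\gamma$ is bounded away from zero near $s$, and there is nothing to prove. Otherwise $|s-t_i|\le\tau/2$ for one active $i$. By \eqref{eq:profile}, $\vartheta((t-t_i)/\tau)$ is then nonincreasing just to the right of $s$. There we have $-\partial_t\gamma\le(|\partial_tG|/G)\gamma$. Hence $u$ is tame.

By Lemma~\ref{lem:cost}, $f\in H^1(\R\times\Omega)\subset C(\R;L^2(\Omega))$, with norm $O(\ve)$. By \eqref{eq:NL2}, \eqref{eq:wclose}, \eqref{eq:e} and Lemma~\ref{lem:cost},
\[
 \sup_{t\in I_0}\|u-w_0\|_\cE\lesssim\ve .
\]
This gives (iii). Finally, $w_0$ is a combination of eigenfunctions with frequencies larger than $\lambda$. By \eqref{eq:modenorm} and \eqref{eq:sizes}, it satisfies $\|w_0\|_\cE\lesssim1$ and $\|w_0\|+\|\partial_tw_0\|_{H^1(\Omega)'}\lesssim1/\lambda$. This gives (ii).
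\end{proof}

\section{Loss of energy}\label{sec:loss}

\subsection{The disk}
We can now state and prove our main result.

\begin{Theorem}[loss of energy]\label{thm:main}
Let $\Omega$ be the unit disk, $0<T_*<T$ and $\eta\in(0,1)$. There are initial data $u_0,u_1\in C^\infty(\overline\Omega)$ of unit energy, with $u_0>0$ and $\partial_\nu u_0=\partial_\nu u_1=0$ on $\Gamma$, and a force
\[
 f\in C([0,T];L^2(\Omega)),\qquad\max_{t\in[0,T]}\|f(t)\|\le\eta,\qquad f=0\text{ on }[T_*,T],
\]
for which the following holds.
\begin{enumerate}[(i)]
\item Problem \eqref{eq:Signorini} has a weak solution $u$ that satisfies \eqref{eq:identity} and $|E[u](t)-1|\le\eta$ for $t\in[0,T_*)$, and that vanishes identically on $[T_*,T]$.
\item Every admissible weak solution coincides with $u$ on $[0,T_*]$, and has zero energy at $T_*$.
\item There is no conservative weak solution, and $u$ is the only dissipative one.
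\end{enumerate}
\end{Theorem}
\begin{proof}
Let $\lambda_j=2^j$, and let $\ve_j$ be the corresponding parameter in \eqref{eq:parameters}. The lengths $\ell_j=\ve_j^{1/4}$ decay geometrically. Set $s_j=T_*-\sum_{i\ge j}\ell_i$. Choose $j_0$ so large that $s_{j_0-1}>0$, that Theorem~\ref{thm:doubling} applies for $j\ge j_0$, and that $6T_{\lambda_j}<\ell_j\le1/5$ for $j\ge j_0-1$.

Take an integer $k_{j_0}\in[K(\lambda_{j_0}),2K(\lambda_{j_0})]$ and a wave $U_{j_0}\in\cM(\lambda_{j_0},k_{j_0})$. For $j=j_0,j_0+1,\dots$ we apply Theorem~\ref{thm:doubling} to $U_j$, with the origin of time moved to $s_j$. This yields the next wave $U_{j+1}\in\cM(\lambda_{j+1},k_{j+1})$, and a tame solution $u^{(j)}$ on $s_j+I_0$ with force $f^{(j)}$. We also set
\[
 u^{(j_0-1)}=U_{j_0}+2\max_{\R\times\Gamma}|U_{j_0}|,\qquad f^{(j_0-1)}=0 .
\]
This is a smooth solution of the homogeneous Neumann problem, with positive trace. It differs from $U_{j_0}$ by a constant of size $O(\ve_{j_0})$.

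For $j\ge j_0-1$, let $\Xi_j(t)$ be a smooth function that rises from zero to one within the middle third of $[s_j,s_{j+1}]$, with $|\Xi_j'|\lesssim\ell_j^{-1}$ and $|\Xi_j''|\lesssim\ell_j^{-2}$. Define
\[
 u=\begin{dcases}
 u^{(j_0-1)},&t\in[0,s_{j_0-1}],\\
 (1-\Xi_j)u^{(j)}+\Xi_ju^{(j+1)},&t\in[s_j,s_{j+1}],\quad j\ge j_0-1,\\
 0,&t\in[T_*,T].
 \end{dcases}
\]
On the middle third of $[s_j,s_{j+1}]$, both $u^{(j)}$ and $u^{(j+1)}$ have positive trace and zero pressure. The same is true of $u$. Thus $u$ is a tame solution on every compact subinterval of $[0,T_*)$. Its force on $[s_j,s_{j+1}]$ is
\[
 f=(1-\Xi_j)f^{(j)}+\Xi_jf^{(j+1)}+2\Xi_j'\,\partial_t\big(u^{(j+1)}-u^{(j)}\big)+\Xi_j''\big(u^{(j+1)}-u^{(j)}\big).
\]
On the middle third, both $u^{(j)}$ and $u^{(j+1)}$ are within $O(\ve_j)$ of $U_{j+1}$ in the norm $\|\cdot\|_\cE$. Hence, on $[s_j,s_{j+1}]$,
\begin{equation}\label{eq:decay}
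 \|f\|\lesssim\ve_j\ell_j^{-2}=\ve_j^{1/2},\qquad\|u\|_\cE\lesssim1,\qquad\|u\|+\|u_t\|_{H^1(\Omega)'}\lesssim\ve_j .
\end{equation}
We extend $f$ by zero to $[T_*,T]$. By \eqref{eq:decay}, $f$ is continuous in $L^2(\Omega)$, $u\in X_+$, and $u_t$ is weakly continuous with $u_t(T_*)=0$.

Let $v\in X_+$. By Lemma~\ref{lem:unique}, $\cL_u(v-u;0,t)\ge0$ for $t<T_*$. This expression is continuous in $t$ and constant on $[T_*,T]$. Thus $u$ is a weak solution on $[0,T]$.

The initial energy lies in $[\pi,2\pi]$. The problem is positively homogeneous, so we may multiply $u$ and $f$ by a constant to make this energy equal to one. By Lemma~\ref{lem:unique}, \eqref{eq:identity} holds on $[0,T_*)$. By \eqref{eq:decay}, for $j_0$ large we have $\|f\|\le\eta$ and $|E[u]-1|\le\eta$ on that interval. This proves (i).

Let $\tilde u$ be an admissible weak solution. By \eqref{eq:localized}, it is also one on every shorter interval $[0,t]$. Lemma~\ref{lem:unique} gives $\tilde u=u$ on $[0,T_*)$. By weak continuity, $\tilde u(T_*)=\tilde u_t(T_*)=0$. This proves (ii). It also shows that
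\[
 \cB[\tilde u](T_*)=-\int_0^{T_*}(f,u_t)=1-\lim_{t\uparrow T_*}E[u](t)\le\eta<1=\cB[\tilde u](0).
\]
Conservative solutions are admissible, so there are none. The same computation shows that $u$ is dissipative. Finally, if $\tilde u$ is dissipative, then $E[\tilde u](t)\le E[\tilde u](T_*)=0$ for $t\ge T_*$, and hence $\tilde u=u$ on $[0,T]$.
\end{proof}

\subsection{Extensions and comments}
The example is not confined to two dimensions.

\begin{Corollary}[higher dimensions]\label{cor:higher}
Let $d\ge3$, and write the points of $\R^d$ as $(x,y)\in\R^2\times\R^{d-2}$. Let $\Omega$ be a smooth bounded domain such that $\Omega\cap\{|y|<1\}=\{|x|<1,\ |y|<1\}$. Then Theorem~\ref{thm:main} holds in $\Omega$, with $u_0\ge0$ on $\Gamma$ in place of $u_0>0$. In particular, it holds in a smooth convex domain of $\R^d$.
\end{Corollary}
\begin{proof}
Let $u$ and $f$ be as constructed in the disk. Fix a smooth $\phi(y)\ge0$ with unit $L^2$ norm and compact support in $\{|y|<1\}$. The gap and the pressure of $\phi u$ are those of $u$ multiplied by $\phi$. Hence $\phi u$ is tame on compact subintervals of $[0,T_*)$, with force $\phi f-u\,\Delta_y\phi$. By \eqref{eq:decay}, this force is continuous in $L^2(\Omega)$, vanishes on $[T_*,T]$, and is $O(\ve_{j_0}^{1/2})$. The initial energy is $1+O(\ve_{j_0}^2)$. The part of the proof of Theorem~\ref{thm:main} that follows \eqref{eq:decay} now applies without change.
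\end{proof}

\begin{Remark}[approximation schemes]
Consider any regularization or numerical scheme whose limits are admissible weak solutions. For the data of Theorem~\ref{thm:main}, each of these limits loses all of its energy at $T_*$. This is so even if every approximation conserves its own energy exactly. Moreover, no admissible weak solution belongs to $C([0,T];H^1(\Omega))\cap C^1([0,T];L^2(\Omega))$.
\end{Remark}

\begin{Remark}[creation of energy]
Definition~\ref{def:weak} is invariant under time reversal. Hence $u(T-t)$ is a weak solution that starts from rest and jumps to nearly unit energy, under an arbitrarily small force. The energy inequality is therefore not a consequence of the variational formulation.
\end{Remark}

\begin{Remark}[scope]
Our force lies in the natural class for solutions of finite energy. We do not know whether it can be taken smooth, or zero. In addition, conservation is understood here at every time, including $T_*$. We do not exclude a weak solution that has zero energy at $T_*$ and regains the lost energy immediately afterwards. Such a solution would be neither dissipative nor continuous in the energy norm.
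\end{Remark}

\end{document}
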